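\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{obs}[thm]{Observation}
\newcommand{\Tm}{\widehat T_-}
\newcommand{\Tp}{\widehat T_+}

\begin{document}

\title[Computing and approximating rotation distance]{Computing and approximating rotation distance between binary trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the rotation distance between two binary trees as an easily computed count plus a penalty. The penalty is a minimum taken on polygons whose size is linear in the penalty itself. From this formula we obtain a polynomial time algorithm which approximates rotation distance within the factor $128/65<1.97$, improving on the factor $2$, and an exact algorithm whose running time is exponential only in the penalty.
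\end{abstract}

\maketitle

\section{Introduction}

The rotation distance $d$ between two binary trees with the same number of leaves is the least number of rotations which turn one into the other \cite{CW}. It is also the flip distance between two triangulations of a convex polygon \cite{STT}. If $l$ diagonals of the first triangulation are missing from the second, then $d\geq l$, and we call $p=d-l$ the \emph{penalty} of the pair. The main facts known about computing $d$ are these.

\begin{thm}\label{thm:known}
Rotation distance
\begin{enumerate}
\item is NP-hard to compute \cite{Do};
\item can be approximated within a factor of $2$ in linear time \cite{CS2};
\item can be computed in time $3.82^{d}$ times a polynomial \cite{LX}.
\end{enumerate}
\end{thm}

The second statement rests on the inequalities $l\leq d\leq 2l$ and does not estimate the penalty at all. Smaller factors are known for special classes of triangulations \cite{LZ}. As far as we know, it has remained open whether any constant less than $2$ can be achieved for all pairs.

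Here we settle this question. We write distance as a count plus a penalty, as do Horak, Stein and Taback \cite{HST}. They compute word length in Thompson's group $F$ with respect to $\{x_0,\dots,x_n\}$, which counts rotations confined to the top $n+1$ nodes on the right side of a tree. Their formula is a count of carets plus twice a penalty, and the penalty is the least weight of an auxiliary structure built on distinguished \emph{penalty carets}. We find a formula of this kind for unrestricted rotations, in which the auxiliary structure lives on a polygon spanned by \emph{penalty vertices}. It has the following consequences.

\medskip
{\bf Theorem \ref{thm:approx}.} There is a polynomial time algorithm which, given two binary trees at rotation distance $d$, finds a sequence of at most $\frac{128}{65}d$ rotations from one to the other.

\medskip
{\bf Theorem \ref{thm:exact}.} A shortest sequence of rotations between two binary trees can be found in time $2^{24p}$ times a polynomial in their size, where $p$ is the penalty.

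\medskip
In the second theorem the distance itself may be arbitrarily large. We do not determine the best possible approximation factor, nor whether there is an approximation scheme.

Section \ref{sec:background} recalls the language of triangulations and reduces the problem to prime pairs. Section \ref{sec:formula} presents the formula and derives it from two lemmas, which are proved in Sections \ref{sec:lift} and \ref{sec:count}. The two theorems above are proved in Sections \ref{sec:approx} and \ref{sec:exact}.

\section{Background on rotation distance}\label{sec:background}

Consider a convex polygon with $N$ vertices. Its boundary edges are its \emph{sides}, and a \emph{chord} is a side or a diagonal. A triangulation has $N-3$ diagonals and $N-2$ triangles. A \emph{flip} takes the quadrilateral formed by two adjacent triangles and replaces its diagonal by the other one. We write $d(T_-,T_+)$ for the least length $|\pi|$ of a flip sequence $\pi$ from $T_-$ to $T_+$.

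The \emph{apex} of a side $e$ in a triangulation is the third vertex of the triangle containing $e$. A flip \emph{moves} $e$ if it changes this apex, that is, if $e$ is an edge of its quadrilateral.

To pass to trees, number the vertices $0,\dots,N-1$ in cyclic order and write chords as intervals. The side $[0,N-1]$ is the root. A chord $[c,c'']$ with $c''-c\geq2$ has a triangle $(c,c',c'')$ under it, with $c<c'<c''$, and its left and right children are $[c,c']$ and $[c',c'']$. The leaves are the sides other than the root, and flips correspond to rotations.

We use two standard tools from \cite{STT}; see also \cite{De,P}.

{\bf Fans.} The \emph{fan at $v$} is the triangulation all of whose diagonals meet the vertex $v$. In any other triangulation, some triangle at $v$ has a diagonal opposite $v$, and flipping that diagonal creates a diagonal at $v$. So one reaches the fan using one flip for each diagonal which misses $v$. In particular, one can always find a flip sequence of length at most $2(N-3)$ from $T_-$ to $T_+$.

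{\bf Contraction.} Identifying the two ends of a side $e$ removes the triangle on $e$ and yields a triangulation of a polygon with $N-1$ vertices. The flips which move $e$ disappear, and all other flips remain flips. By repeating this we may collapse several arcs of the boundary to single vertices. A triangle or a flip survives exactly when its vertices remain distinct.

Suppose that $T_-$ and $T_+$ have no common diagonal. A \emph{separating triangle} consists of three vertices which are pairwise joined by chords of $T_-\cup T_+$, but which form a triangle of neither triangulation.

\begin{lemma}\label{lem:split}
If $(T_-,T_+)$ has a common diagonal or a separating triangle, then it splits into two pairs on smaller polygons. The numbers $d$ and $l$ are the sums of the corresponding numbers for these pairs, and flip sequences for the two pairs combine into one for $(T_-,T_+)$ whose length is the sum of their lengths.
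\end{lemma}

\begin{proof}
Given a common diagonal $uv$, cut along it. Only the lower bound on $d$ needs proof, and it is due to \cite{STT}. Each piece is obtained by collapsing the interior of the opposite arc onto $u$. A flip which survives both collapses would have at most one vertex other than $v$ on each arc, which is impossible.

Now suppose that there is no common diagonal and that $uvr$ is a separating triangle. It contains a diagonal of each triangulation. By symmetry we may assume that $uv$ is a diagonal of $T_+$ and that $ur$ and $vr$ are chords of $T_-$. Let $I$ be the closed arc from $u$ to $v$ which avoids $r$.

The first pair is obtained by collapsing all vertices outside $I$ onto $r$. It consists of the part of $T_-$ on the polygon $I\cup\{r\}$, and the part of $T_+$ on $I$ together with the triangle $uvr$. The second pair is obtained by collapsing the interior of $I$ onto $u$. Both polygons have at least four vertices, neither pair has a common diagonal, and the numbers of diagonals add up to $N-3$.

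A flip sequence for the first pair can be performed inside $T_-$. It creates $uv$, after which a sequence for the second pair leads to $T_+$. Conversely, a flip which survives the first collapse has at least three vertices in $I$, so it does not survive the second. Hence $d$ is additive.
\end{proof}

We call a pair \emph{prime} if $N\geq4$ and it has neither a common diagonal nor a separating triangle. For a prime pair, $l=N-3$. Cutting first along common diagonals, and then along separating triangles, splits any pair in polynomial time into at most $N$ prime pairs and single triangles. The penalty is additive under this splitting. A prime pair with $N=4$ has distance one.

\section{Computing rotation distance from penalty vertices}\label{sec:formula}

From here to the end of Section \ref{sec:count}, $(T_-,T_+)$ is a prime pair with $N\geq5$. Our aim is to isolate the part of the polygon which is responsible for the penalty.

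\begin{defn}
A vertex is \emph{plain} if it meets exactly one diagonal of $T_-$ and exactly one diagonal of $T_+$. Every other vertex is a \emph{penalty vertex}. We write $s$ and $k$ for the numbers of plain vertices and penalty vertices, so that $N=s+k$.
\end{defn}

Each triangulation has at least two vertices which meet none of its diagonals. No vertex has this property in both, since there is no common diagonal. Thus $k\geq4$.

\subsection{Constructing the skeleton}

A \emph{run} is a maximal nonempty arc of plain vertices.

\begin{obs}\label{obs:run}
Let $x_1,\dots,x_w$ be a run between the penalty vertices $x_0$ and $x_{w+1}$. The sides $x_ix_{i+1}$, for $0\leq i\leq w$, all have the same apex $a$ in $T_-$ and the same apex $b$ in $T_+$. The vertices $a$ and $b$ are distinct penalty vertices, different from $x_0$ and $x_{w+1}$.
\end{obs}

Indeed, the two sides at a plain vertex have the same apex, and $a\neq b$ because there is no common diagonal. In $T_-$ the vertex $a$ is joined to $x_0$, $x_1$ and $x_2$. If $a$ were plain, then $x_0$ and $x_2$ would be its two neighbors on the boundary, giving $N=4$. The same applies to $b$.

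The \emph{skeleton} is the polygon spanned by the $k$ penalty vertices. Deleting the plain vertices from $T_-$ and $T_+$ leaves triangulations $\Tm$ and $\Tp$ of the skeleton, again with no common diagonal. Each run is replaced by a side $e=x_0x_{w+1}$, which has apexes $a(e)=a$ in $\Tm$ and $b(e)=b$ in $\Tp$. We give this side the \emph{weight} $w(e)=w$, and give all other sides weight zero. For a set $S$ of sides, $w(S)$ denotes the total weight.

A run of $w$ vertices can always be put out of the way at the start and restored at the end, using $2w$ flips. If it can instead be swung directly from $a$ to $b$, it costs only $w$. The next definition says when this is possible.

\begin{defn}\label{def:carry}
Let $\pi$ be a flip sequence from $\Tm$ to $\Tp$, and let $S$ be a set of sides of positive weight. Then $\pi$ \emph{carries} $S$ if
\begin{enumerate}
\item each side in $S$ is moved by exactly one flip of $\pi$;
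\item no flip of $\pi$ moves two sides in $S$; and
\item no triangle of a triangulation in $\pi$ has two sides in $S$.
\end{enumerate}
In this case the \emph{penalty weight} of $(\pi,S)$ is
$$p(\pi,S)=\bigl(|\pi|-(k-3)\bigr)+\sum_{e\notin S}w(e).$$
\end{defn}

\begin{thm}\label{thm:formula}
For every prime pair with $N\geq5$,
$$d(T_-,T_+)=N-3+p,\qquad p=\min\{\,p(\pi,S)\mid \pi\text{ carries }S\,\}.$$
Moreover, the skeleton has at most $8p-2$ vertices.
\end{thm}

\begin{example}
Let the vertices in cyclic order be $t,x_1,\dots,x_w,u,v,y_1,\dots,y_{w'},z$, with $w,w'\geq1$. In $T_-$, join $v$ to $t$ and to every $x_i$, and join $t$ to every $y_j$. In $T_+$, join $z$ to $u$ and to every $x_i$, and join $u$ to every $y_j$. This pair is prime, and its skeleton is the quadrilateral $tuvz$. Every flip of the skeleton moves both weighted sides, so only one of them can be carried. Hence $p=\min(w,w')$.
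\end{example}

\begin{example}
Let the vertices be $u,x_1,\dots,x_i,v,y_1,\dots,y_j$, with $i,j\geq3$. Let $T_-$ contain $x_1y_1$ and be a fan at $v$ on one side of it and a fan at $u$ on the other. Let $T_+$ contain $x_iy_j$ and again be a fan at $v$ on one side and at $u$ on the other. This pair is prime, with penalty vertices $u,v,x_1,x_i,y_1,y_j$. Flip $x_1y_1$ to $uv$, swing both fans, and flip $uv$ to $x_iy_j$. This gives $p=1$, so the bound $k\leq8p-2$ is attained.
\end{example}

\subsection{Comparison with known methods}

Theorem \ref{thm:formula} resembles the formula of \cite{HST}, although no result of that paper is used. In both formulas the first term counts work which must be done in any case, and the second is a minimum over structures on a distinguished subset. In \cite{HST} the penalty comes from bringing carets within reach of the generators. Here it comes from the order in which the runs must be swung.

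The choice between handling a bundle of parallel edges directly and putting it aside appears in work of Bjerkevik, Kleist, Ueckerdt and Vogtenhuber on non-crossing spanning trees \cite{BKUV}, and in Dorfer's hardness proof \cite{Do}. Those authors start with a pair and enlarge its bundles until all other flips are negligible. We go in the opposite direction, and show that every prime pair with small penalty consists mostly of such bundles.

The earlier exact algorithms \cite{CS1,Lu,KSX,LX} have running times governed by $d$. The first two begin by reducing to polygons of size linear in $d$. The skeleton has size linear in $p$.

\subsection{Proof of Theorem \ref{thm:formula}}

The theorem follows from two lemmas, whose proofs occupy the next two sections.

\begin{lemma}\label{lem:lift}
If $\pi$ carries $S$, then one can construct in polynomial time a flip sequence from $T_-$ to $T_+$ of length $|\pi|+2s-w(S)$. Conversely, given a flip sequence from $T_-$ to $T_+$ of length $L$, there is a pair $(\pi,S)$ such that $\pi$ carries $S$ and $|\pi|+2s-w(S)\leq L$.
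\end{lemma}

\begin{lemma}\label{lem:count}
If $d(T_-,T_+)=N-3+p$, then $k\leq8p-2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
The weights of all sides sum to $s$, and $N=s+k$. Therefore
$$|\pi|+2s-w(S)=N-3+p(\pi,S).$$
The formula now follows from Lemma \ref{lem:lift}, and the bound on the skeleton is Lemma \ref{lem:count}.
\end{proof}

\section{Proof of Lemma \ref{lem:lift}}\label{sec:lift}

\begin{proof}
{\bf From the skeleton to the polygon.} Suppose that $\pi$ carries $S$. Let $e\notin S$ have the run $x_1,\dots,x_w$. In $T_-$, the polygon $x_0,\dots,x_{w+1},a(e)$ is a fan at $a(e)$. Turn it into the fan at $x_0$ using $w$ flips. The run is then cut off by the chord $e$. At the very end, once the apex of $e$ has become $b(e)$, another $w$ flips will produce the fan at $b(e)$. These operations use $2(s-w(S))$ flips in all.

In between we follow $\pi$, keeping the run of each $e\in S$ joined to the current apex of $e$. By condition (3) of Definition \ref{def:carry}, this always describes a triangulation. A flip of $\pi$ which moves no side in $S$ is performed as it stands.

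By (1) and (2), each remaining flip moves a single side $e\in S$, and changes its apex from $a(e)$ to $b(e)$. Its quadrilateral, together with the run of $e$, is a polygon with $w(e)+4$ vertices. This polygon must be changed from the fan at $a(e)$ to the fan at $b(e)$, which takes $w(e)+1$ flips. The total length is
$$2(s-w(S))+|\pi|+w(S)=|\pi|+2s-w(S).$$

{\bf From the polygon to the skeleton.} Take a flip sequence of length $L$ from $T_-$ to $T_+$. We continue to call a vertex plain if it was plain in the original pair. Contracting a side with a plain endpoint shortens one run by a vertex and leaves the pair otherwise unchanged. It deletes exactly the flips which move that side. There is at least one such flip, since the two apexes of a run differ.

As long as some side with a plain endpoint is moved at least twice, contract it. When this process stops we have a flip sequence $\sigma$ on a polygon $Q$, in which every side with a plain endpoint is moved exactly once. Let $S$ be the set of sides of the skeleton whose runs have not disappeared.

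For each $e\in S$, choose one side $e^*$ of $Q$ in the arc between the ends of $e$, and contract all other sides of that arc. This turns $\sigma$ into a flip sequence $\pi$ from $\Tm$ to $\Tp$. Each vertex in the run of a side outside $S$ has saved at least two flips, and every other plain vertex has saved at least one. Hence $|\pi|\leq L-2s+w(S)$.

It remains to check that $\pi$ carries $S$. Throughout $\sigma$, the apex of $e^*$ is $a(e)$ or $b(e)$. These are penalty vertices different from the ends of $e$. So the triangle on $e^*$ survives the contractions and becomes the triangle on $e$, with the same apex. This proves (1).

The vertices of the flip which moves $e^*$ are $a(e)$, $b(e)$ and the ends of $e^*$. They include a vertex from the run of $e$ and none from any other run. This proves (2).

Finally, suppose that $e=uv$ and $f=vr$ belong to $S$ and that the triangle $uvr$ occurs in $\pi$. At the corresponding moment of $\sigma$, the apex of $e^*$ is $r$ and the apex of $f^*$ is $u$. Let $x$ and $y$ be plain endpoints of $e^*$ and $f^*$. The cyclic order is $u,x,v,y,r$, so the chords $xr$ and $yu$ cross. Both are present, which is a contradiction. This proves (3).
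\end{proof}

\section{Proof of Lemma \ref{lem:count}}\label{sec:count}

Following \cite{STT}, we regard a flip as a tetrahedron, whose faces are the two triangles it destroys and the two it creates.

\begin{proof}
Let $G$ be the graph formed by the chords of $T_-$ and $T_+$, and put $m=N-3$.

No four vertices are pairwise adjacent in $G$. To see this, suppose that $t,u,v,z$ are four such vertices, in cyclic order. Then $tv$ is a diagonal of one triangulation, say $T_-$, and $uz$ is a diagonal of the other. There is no separating triangle, so $tuv$ and $tvz$ are triangles of $T_-$, while $tuz$ and $uvz$ are triangles of $T_+$. The four chords $tu,uv,vz,zt$ then belong to both triangulations and must be sides. This gives $N=4$, contrary to assumption.

Fix a shortest flip sequence, which has $m+p$ flips. A triangle may appear and disappear several times, and we call each period of its presence a \emph{face}. A face is \emph{initial} or \emph{final} if it is present at the start or at the end. No face is both, since there is no common diagonal. Initial and final faces are \emph{outer}, and the others are \emph{inner}. Each of the $2m+2$ outer faces belongs to one flip, and each inner face belongs to two. So the number of inner faces is
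$$\tfrac12\bigl(4(m+p)-(2m+2)\bigr)=m+2p-1.$$

Three faces of a flip contain all six chords between its vertices. Hence a flip has at most two outer faces. If $h_j$ flips have exactly $j$ outer faces, then $h_0+h_1+h_2=m+p$ and $h_1+2h_2=2m+2$. Consequently
$$2h_0+h_1=2p-2.$$
The number of inner faces belonging to a flip with fewer than two outer faces is thus at most $4h_0+3h_1\leq6p-6$.

Now consider a flip with two outer faces, $xyu$ and $xyv$. Five of its six chords lie in $G$, so $uv$ does not. There are three possibilities.
\begin{enumerate}
\item Both faces are initial. Then the flip creates $uv$.
\item Both faces are final. Then the flip removes $uv$.
\item One face is initial and the other is final. Then $xy$ lies in both triangulations and is a side. We call such a flip a \emph{swing}.
\end{enumerate}
At least $m$ flips create diagonals of $T_+$, so at most $p$ flips create chords outside $G$. Hence at most $p$ flips remove such chords. There are therefore at most $2p$ flips of the first two kinds, and they have at most $4p$ inner faces. It follows that at least
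$$(m+2p-1)-(6p-6)-4p=m-8p+5$$
inner faces belong to two swings.

Take such a face. It has exactly one edge outside $G$, say $uv$, and we let $x$ be its third vertex. One of its swings has the outer faces $xyu$ and $xyv$, and the other has the outer faces $xy'u$ and $xy'v$, where $xy$ and $xy'$ are sides. An outer face belongs to only one flip, so $y\neq y'$. Thus $y$ and $y'$ are the two neighbors of $x$ on the boundary.

Say that $xyu$ lies in $T_-$. If $xy'u$ lay in $T_+$, then $xu$ would be a common diagonal. So both sides at $x$ have apex $u$ in $T_-$ and apex $v$ in $T_+$, which means that $x$ is plain.

The vertex $x$ determines the two swings, since they are the flips which end the initial faces on its two sides. These flips have only one face in common. Different faces therefore give different plain vertices, and $s\geq m-8p+5$. Hence $k=m+3-s\leq8p-2$.
\end{proof}

\section{Rotation distance can be approximated within $128/65$}\label{sec:approx}

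The factor $2$ of Cleary and St.~John \cite{CS2} is obtained by cutting along common diagonals and passing through a fan in each piece. Li and Zhang \cite{LZ} gave a smaller factor which depends on the maximum degree and tends to $2$ as the degree grows. They also gave the factor $1.97$ for triangulations without internal triangles. The following theorem makes no assumption on the pair.

\begin{thm}\label{thm:approx}
There is a polynomial time algorithm which, given two binary trees at rotation distance $d$, finds a sequence of at most $\frac{128}{65}d$ rotations from one to the other.
\end{thm}

We first outline the argument for a prime pair. If the penalty is large, passing through a fan is already good enough. If it is small, the skeleton is small and nearly all vertices lie in runs. We divide the weighted sides into six classes, and carry each class by a flip sequence of length linear in $k$. One class has at least a sixth of the weight, and the flips saved on its runs outweigh those spent on the skeleton.

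Sorting bundles into a few classes which can each be handled directly is an idea from \cite{BKUV}. The essential point here is the linear bound on the length.

By construction, no triangle of $\Tm$ has two sides of positive weight. Some triangle has two sides, so some side has weight zero. Take it as the root, and number the vertices of the skeleton $0,\dots,k-1$. A side $e=[x,x+1]$ of positive weight, with apexes $a=a(e)$ and $b=b(e)$, falls into one of six classes according to the order of $a$, $b$ and $e$:
$$a<e<b,\quad b<e<a,\quad a<b<e,\quad b<a<e,\quad e<b<a,\quad e<a<b.$$
Up to reflecting the polygon and exchanging $\Tm$ with $\Tp$, only the first and third need to be treated.

\begin{lemma}\label{lem:opposite}
Let $S$ be the class $a<e<b$. One can construct in polynomial time a flip sequence which carries $S$ and has length at most $2(k-3)+|S|$.
\end{lemma}

\begin{proof}
For $0\leq y\leq k-1$, take the diagonals of $\Tm$ contained in $[0,y]$ and the diagonals of $\Tp$ contained in $[y,k-1]$. Complete them to a triangulation $U_y$ using diagonals at $0$. Then $U_{k-1}=\Tm$ and $U_1=\Tp$.

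For $x=k-2,\dots,1$, we pass from $U_{x+1}$ to $U_x$ as follows. First flip the diagonals $[c,x+1]$ of $\Tm$ with $c>0$, from longest to shortest. Each becomes a diagonal at $0$. Then create the diagonals $[x,c]$ of $\Tp$, from shortest to longest, each by flipping a diagonal at $0$. Every flip is charged to a different diagonal of $\Tm$ or $\Tp$, so there are at most $2(k-3)$ flips.

Let $e=[x,x+1]\in S$. Its triangle is untouched before step $x$, when it lies under $[a,x+1]$, and after step $x$, when it lies under $[x,b]$. If $a=0$, nothing is removed in the first half of step $x$. The first flip of the second half then changes the apex of $e$ directly from $a$ to $b$.

If $a>0$, the last flip of the first half is $[a,x+1]\to[0,x]$, and the first flip of the second half is $[0,x+1]\to[x,b]$. Replace these two flips by the three flips
$$[0,x+1]\to[a,b],\qquad [a,x+1]\to[x,b],\qquad [a,b]\to[0,x].$$
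They have the same overall effect, and only the middle one moves $e$.

The resulting sequence has the stated length. It moves each side in $S$ exactly once, and different sides at different steps, from right to left. Suppose that two sides in $S$ lay in one triangle. The left one would have its apex on its right, so it would already have been moved. The right one would have its apex on its left, so it would not. This contradicts the order of the steps.
\end{proof}

For the other class we need a bound on the cost of detaching the last leaf of a binary tree. Write $(A,B)$ for the tree with left subtree $A$ and right subtree $B$. A tree with at least two leaves has the form
$$A=(B_1,(B_2,\dots,(B_j,\ell)\dots)),$$
where $\ell$ is its last leaf and $j\geq1$. Using $j-1$ rotations at the root, we can turn it into $(A',\ell)$, where
$$A'=(\dots((B_1,B_2),B_3),\dots,B_j).$$
We call the passage from $A$ to $A'$ a \emph{pop}. This is the linking rule of Okasaki's catenable lists \cite{O}, written in terms of rotations, and the following potential is adapted from his analysis.

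Let $\Phi(A)$ be the maximum, over all leaves of $A$, of the number of right steps minus the number of left steps on the path from the root to that leaf. Thus $\Phi=0$ for a single leaf, and
\begin{equation}\label{eq:join}
\Phi\bigl((A,B)\bigr)=\max\{\Phi(A)-1,\ \Phi(B)+1\}\geq1 .
\end{equation}
The path to the root of $B_i$ contributes $i-2$ in $A$. In $A'$ it contributes $1-(j-i)$ if $i\geq2$, and $-(j-1)$ if $i=1$. In either case the change is at most $3-j$. So the number of rotations in a pop satisfies
\begin{equation}\label{eq:pop}
j-1\leq2+\Phi(A)-\Phi(A').
\end{equation}

\begin{lemma}\label{lem:same}
Let $S$ be the class $a<b<e$, and let $\lambda$ be the number of leaves of $\Tm$ which are left children. One can construct in polynomial time a flip sequence which carries $S$ and has length at most $3k-7+\lambda$.
\end{lemma}

\begin{proof}
We visit the nodes of $\Tm$, children before parents. While visiting a node $\nu$ we flip only diagonals strictly under $\nu$. After the visit, the part of the triangulation under $\nu$ will consist of a binary tree $A_\nu$ whose leaves are \emph{blocks}. A block is a chord of $\Tp$ under which the current triangulation agrees with $\Tp$. Nothing under a block is flipped again.

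If $\nu$ is a side, then $A_\nu$ is the single block $\nu$. Otherwise let $\nu_1$ and $\nu_2$ be its children. If $\nu_2\notin S$, we make no flips and set $A_\nu=(A_{\nu_1},A_{\nu_2})$.

Suppose that $\nu_2=e=[x,x+1]\in S$, so that $\nu=[a,x+1]$ and $\nu_1=[a,x]$, with $a<b<x$. The vertex $b$ is not interior to a block of $A_{\nu_1}$, because such a block would cross the diagonal $[b,x+1]$ of $\Tp$. We make three sets of flips.
\begin{enumerate}
\item Pop the blocks in $[b,x]$ from $A_{\nu_1}$, one at a time. This leaves a tree $A'$ under $[a,b]$, and joins $a$ to the endpoints of all the popped blocks.
\item Replace this fan by the triangle $(a,b,x)$ and the part of $\Tp$ under $[b,x]$. This is the reverse of flipping to a fan, so each flip creates a diagonal of $\Tp$.
\item Flip $[a,x]$ to $[b,x+1]$, which is also a diagonal of $\Tp$.
\end{enumerate}
Now $[b,x+1]$ is a block, and we set $A_\nu=(A',[b,x+1])$.

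After visiting the root, pop its tree until only one block remains. The blocks are then joined by a fan at $0$, which we replace by $\Tp$ as in (2).

A side $e\in S$ is moved only by its own flip (3). Before that flip its triangle lies outside every region in which we have worked, and afterwards it lies under a block. The apex of $e$ is always on its left, so two sides in $S$ never lie in one triangle. Hence the sequence carries $S$.

Each flip outside the pops creates a diagonal of $\Tp$ which is never removed, so there are at most $k-3$ of these. To count the others, let $n_\nu$ be the number of pops made under $\nu$ by the end of its visit, and let $R_\nu$ be the number of rotations they use. Let $\lambda_\nu$ be the number of leaves of $\Tm$ strictly under $\nu$ which are left children. We claim that
\begin{equation}\label{eq:inv}
R_\nu+\Phi(A_\nu)\leq2n_\nu+\lambda_\nu .
\end{equation}
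This is clear for a side. If $\nu$ is not a side, then $A_\nu$ has at least two leaves, so $\Phi(A_\nu)\geq1$.

Suppose that $\nu_2\notin S$. By \eqref{eq:join}, $\Phi(A_\nu)\leq\Phi(A_{\nu_1})+\Phi(A_{\nu_2})$ unless $\nu_1$ is a side. In that case the potential exceeds this sum by one, which is paid for by the left leaf $\nu_1$.

Suppose that $\nu_2\in S$. By \eqref{eq:pop}, each pop preserves the inequality. If $A'$ has at least two leaves, then $\Phi(A_\nu)\leq\Phi(A')$ by \eqref{eq:join}. If $A'$ is a single block, then the last pop used no rotations and was applied to a tree of potential $1=\Phi(A_\nu)$. In that case \eqref{eq:inv} follows from the inequality which held before that pop. This proves the claim.

The final pops also obey \eqref{eq:pop}, so all pops together use at most $2n+\lambda$ rotations, where $n$ is their number. The blocks which can be popped are the leaves of $\Tm$ outside $S$, and one block $[b,x+1]$ for each side in $S$. That makes $k-1$ blocks. Each is popped at most once and one remains, so $n\leq k-2$. The total length is at most $2(k-2)+\lambda+(k-3)$.
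\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
By Lemma \ref{lem:split}, it suffices to treat a prime pair, and we may assume that $N\geq5$. Put $m=N-3$, so that $d=m+p$.

Let $S_1,\dots,S_6$ be the six classes. Lemmas \ref{lem:opposite} and \ref{lem:same}, with their symmetric versions, give flip sequences $\pi_i$ carrying $S_i$. The first two have total length at most
$$4(k-3)+(k-1)=5k-13.$$
For the other four, the term $\lambda$ counts in turn the left leaves and the right leaves of $\Tm$ and of $\Tp$. Each of these trees has $k-1$ leaves, so the four sequences have total length at most
$$4(3k-7)+2(k-1)=14k-30.$$

Apply Lemma \ref{lem:lift} to each pair $(\pi_i,S_i)$. Since $\sum_i w(S_i)=s$, we obtain six flip sequences from $T_-$ to $T_+$ of total length at most
$$19k-43+11s=11m+8k-10.$$
By Lemma \ref{lem:count}, this is less than $11m+64p$.

The algorithm returns the shortest of these six sequences and a seventh which passes through a fan. Its length $L$ satisfies both $L\leq2m$ and $L\leq(11m+64p)/6$. Therefore
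$$L\leq\frac{53}{65}\cdot2m+\frac{12}{65}\cdot\frac{11m+64p}{6}=\frac{128}{65}(m+p)=\frac{128}{65}\,d .$$
Every step takes polynomial time, and none requires knowledge of $p$.
\end{proof}

\section{Exact computation when the penalty is small}\label{sec:exact}

Cleary and St.~John \cite{CS1} showed that rotation distance is fixed-parameter tractable in the parameter $d$, and faster algorithms followed in \cite{Lu,KSX,LX}. For a pair without common diagonals, however, $d\geq N-3$. These bounds are then exponential in $N$ even when just one extra flip is needed. Theorem \ref{thm:formula} lets us replace $d$ by $p$, which is at most $d/2$ and may be far smaller.

\begin{thm}\label{thm:exact}
A shortest sequence of rotations between two binary trees can be found in time $2^{24p}$ times a polynomial in their size, where $p$ is the penalty.
\end{thm}

\begin{proof}
Split the pair into prime pairs. The penalty is additive, so each has penalty at most $p$. Consider one with $N\geq5$. Its skeleton has $k<8p$ vertices by Theorem \ref{thm:formula}.

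For each set $S$ of sides of positive weight, form the following directed graph. Its vertices are the triangulations of the skeleton in which every $e\in S$ has apex $a(e)$ or $b(e)$, and no triangle has two sides in $S$. Its edges are the flips which either move no side in $S$, or move exactly one such side $e$ and change its apex from $a(e)$ to $b(e)$. The directed paths from $\Tm$ to $\Tp$ are exactly the flip sequences which carry $S$.

There are at most $2^k$ sets $S$. Each graph has at most $4^k$ vertices, with fewer than $k$ edges leaving each. Breadth-first search therefore finds a pair $(\pi,S)$ of least penalty weight in time $8^k\leq2^{24p}$ times a polynomial. By Theorem \ref{thm:formula}, the sequence constructed from it in Lemma \ref{lem:lift} is a shortest one. Lemma \ref{lem:split} combines these sequences into a shortest sequence for the original pair.
\end{proof}

\end{document}
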